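\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[A pair correlation criterion for Poisson statistics]{A pair
  correlation criterion for Poisson statistics of sumsets, and an
  application to integers with missing digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider finite subsets of the circle that are sumsets with many
  summands, each summand being a dilate of a fixed set $D$ of
  integers. If $D$ has a large overlap with $D+1$, we prove that an
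  upper bound on pair correlations forces the local statistics to
  converge in distribution to those of a Poisson process. No estimate
  on correlations of higher order is assumed.

  As an application, let $a_1 < a_2 < \cdots$ be the positive integers
  that avoid a given digit in a base $b \geq 6$. We prove that the gaps
  of the sequence $(\alpha a_n)$ modulo one are exponentially
  distributed, for all $\alpha$ outside a set of Hausdorff dimension
  less than one. The same holds for many sparser digit sets, and for
  the palindromes of a given length. To our knowledge, these are the
  first explicit integer sequences of polynomial growth for which
  Poisson gaps are established for almost every dilate.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Local statistics}

Let $A = (x_1, \ldots, x_N)$ be a list of points of $\T = \R/\Z$,
repetitions being allowed. Choosing $x \in \T$ uniformly at random, we
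obtain the point process
\[
\xi_A = \sum_{n=1}^N \sum_{l \in \Z} \delta_{N (x_n - x + l)}
\]
on $\R$. A sequence of lists $A_N$, where $A_N$ has $N$ points, has
\emph{Poisson local statistics} if $\xi_{A_N}$ converges in
distribution to the Poisson process of intensity one. We allow $N$ to
run through any infinite set of integers.

This property determines the distribution of the gaps. Let $s_1/N,
\ldots, s_N/N$ be the lengths of the arcs between neighbouring points
of $A_N$. The probability that $\xi_{A_N}$ has no point in $[0,s]$ is
$N^{-1} \sum_j \max \{ s_j - s, 0 \}$. These functions of $s$ are
convex, so if they converge to $e^{-s}$, then their one-sided
derivatives converge too, and
\begin{equation} \label{eq:gaps}
  \lim_{N \to \infty} \frac{1}{N} \# \{\, j : s_j > s \,\} = e^{-s}
  \qquad \text{for all } s > 0.
\end{equation}

A central problem in the subject is to prove \eqref{eq:gaps} for $A_N
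= (\alpha a_1, \ldots, \alpha a_N)$, where $(a_n)$ is a given sequence
of integers and $\alpha$ is typical. Rudnick and Zaharescu \cite{RZ}
solved it for lacunary sequences. For $a_n = n^d$ with $d \geq 2$,
Rudnick and Sarnak \cite{RS} proved that the pair correlation is
Poissonian for almost all $\alpha$, and Aistleitner, Larcher and Lewko
\cite{ALL} extended this to all sequences with a power saving in the
additive energy. The law \eqref{eq:gaps} is conjectured for the
squares, and was obtained in \cite{RSZ} along a subsequence for
certain very well approximable $\alpha$. Correlations of a fixed order
are known for powers whose exponent is large in terms of that order,
see \cite{LRT} and \cite{TY}. Outside the setting of dilated integers,
\eqref{eq:gaps} is known for $(\alpha^n)$ with typical $\alpha > 1$
\cite{ABTY}, and for $(\alpha (\log n)^c)$ with $c > 1$ \cite{LT}.

The usual route to \eqref{eq:gaps} for almost all $\alpha$ is to
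compute the mean and the variance in $\alpha$ of the $k$-point
correlation sums, for every $k$. For a sequence of polynomial growth
this cannot work as it stands. When $0 < \alpha < 1/(N a_N)$, all $N$
points lie in an arc of length $1/N$, so the mean of the $k$-point
correlation sum is at least a constant times $N^{k-2}/a_N$. This is
unbounded if $k$ is large.

We give a criterion in which only pairs of points appear. It concerns
finite sets $D \subset \Z$ such that
\begin{equation} \label{eq:overlap}
  \rho := \frac{\# (D \cap (D+1))}{\# D} > \frac{1}{\sqrt{2}}.
\end{equation}
For instance, any set of at least four consecutive integers satisfies
\eqref{eq:overlap}. We write $u \cdot \gamma = u_1 \gamma_1 + \cdots +
u_m \gamma_m$ for $u \in \Z^m$ and $\gamma \in \T^m$.

\begin{theorem} \label{the:criterion}
  Let $D$ satisfy \eqref{eq:overlap}, let $g \notin D$ be an integer
  at distance one from $D$, and put $D^+ = D \cup \{g\}$. Let $A_N$ be
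  lists of $N$ points of $\T$. Suppose that for every fixed $m$ and
  all large $N$ there are points $y_1, \ldots, y_M \in \T$ and $\gamma
  \in \T^m$, all depending on $m$ and $N$, such that the following
  holds as $N \to \infty$.
  \begin{itemize}
  \item[i)] By adding and deleting $o(N)$ points, $A_N$ can be turned
    into the list of the points $y_p + u \cdot \gamma$, where $1 \leq
    p \leq M$ and $u \in D^m$.
  \item[ii)] For all $u, u' \in (D^+)^m$ and every bounded interval
    $J$, the number of pairs $(p,p')$ with $(p,u) \neq (p',u')$ and
    \[
    (y_p + u \cdot \gamma) - (y_{p'} + u' \cdot \gamma) \in J/M + \Z
    \]
    is at most $(|J| + o(1)) M$.
  \end{itemize}
  Then $(A_N)$ has Poisson local statistics.
\end{theorem}

Section~\ref{sec:criterion} contains the proof. We turn to the
applications.

\subsection{Integers with missing digits}

Let $b$ be a base and let $D$ be a proper subset of $\{0, 1, \ldots,
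b-1\}$ with at least two elements. Denote by $a_1 < a_2 < \cdots$ the
positive integers all of whose digits in base $b$ belong to $D$. Then
$a_n$ is comparable to $n^\theta$, where $\theta = \log b / \log \#
D$.

\begin{theorem} \label{the:digits}
  Assume that $D$ satisfies \eqref{eq:overlap}. For all $\alpha \in
  \R$ outside a set of Hausdorff dimension less than one, the lists
  $(\alpha a_1, \ldots, \alpha a_N)$ have Poisson local statistics as
  $N$ tends to infinity through all integers. In particular,
  \eqref{eq:gaps} holds for these $\alpha$.
\end{theorem}

The admissible exponents $\theta$ are dense in $(1,\infty)$. For
example, $b = 16$ and $D = \{0,1,2,3\}$ give a sequence that grows
like the squares.

\begin{corollary} \label{cor:onedigit}
  The conclusion of Theorem~\ref{the:digits} holds for the integers
  that avoid any one given digit in any base $b \geq 6$.
\end{corollary}

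\begin{proof}
  If the missing digit is $0$ or $b-1$, then $\rho = (b-2)/(b-1) \geq
  4/5$. Otherwise the same integers are described in base $b^2$ by the
  digit set $D + bD$. This set has $(b-1)^2$ elements, and $(b-3)(b-1)
  + (b-3)$ of them have their successor in the set. The ratio
  $b(b-3)/(b-1)^2$ is at least $18/25 > 1/\sqrt{2}$.
\end{proof}

The criterion also applies to sets where all digits are allowed, but
tied to each other.

\begin{theorem} \label{the:palindromes}
  Let $b \geq 4$, and let $\mathcal{P}_n$ be the set of palindromes
  with $n$ digits in base $b$. For all $\alpha \in \R$ outside a set
  of Hausdorff dimension less than one, the lists $(\alpha a)_{a \in
    \mathcal{P}_n}$ have Poisson local statistics as $n \to \infty$.
\end{theorem}

\begin{remark}
  The exceptional set in Theorem~\ref{the:digits} has dimension at
  least $2/(1+\theta)$. Indeed, let $\tau > 1 + \theta$ and suppose
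  that $|\alpha - p/r| < r^{-\tau}$ for infinitely many fractions
  $p/r$. With $N = \lfloor r \log r \rfloor$, all $N$ points are within
  $o(1/N)$ of multiples of $1/r$, so \eqref{eq:gaps} fails. By the
  Jarn\'{\i}k--Besicovitch theorem, such $\alpha$ form a set of
  dimension $2/\tau$.
\end{remark}

\begin{remark}
  Our results do not settle the conjecture for the squares, and
  \eqref{eq:overlap} excludes some digit sets, such as $\{0,2\}$ in
  base $3$. Also, what we prove is convergence in distribution. We do
  not claim that the correlation sums of higher order converge.
\end{remark}

Theorems~\ref{the:digits} and \ref{the:palindromes} are deduced from
Theorem~\ref{the:criterion} in Section~\ref{sec:applications}.

\section{Proof of Theorem~\ref{the:criterion}} \label{sec:criterion}

We pass to the limit before looking at any moment of order higher than
two, and we let every point carry its digits $u_i$ as a mark. The
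limiting process has two symmetries, and these determine its moments
one after the other. Comparing a configuration with a modified one
that has the same law is the idea behind Stein's method of
exchangeable pairs, see \cite{CDM}. The averaging argument in
Lemma~\ref{lem:extra} is the one familiar from $L^2$ proofs of de
Finetti's theorem. For standard facts on point processes we refer to
\cite{Kallenberg}.

Replacing $D$, $g$ and $\gamma$ by their negatives if necessary, we
assume that $g - 1 \in D$. We put
\[
q = \# D, \qquad F = D \cap (D+1),
\]
so that $\# F = \rho q$, and both $F$ and $F - 1$ are subsets of $D$.

\subsection{A proposition on point processes}

Let $X$ be the set of sequences $u = (u_1, u_2, \ldots)$ in $D^+$ in
which $g$ occurs only finitely many times. We call $u_i$ the $i$th
digit. Sorting the sequences according to the positions of the digit
$g$, we see $X$ as a countable disjoint union of copies of $D^\N$. We
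declare each copy to be open, and give it the product topology. Then
$X \times \R$ is locally compact and second countable.

A \emph{box of level $\ell$} is a set of the form
\[
C = \{\, (u,t) \in X \times \R : (u_1, \ldots, u_\ell) = w,\ u_i \in D
\text{ for } i > \ell,\ t \in J \,\},
\]
where $w \in (D^+)^\ell$ and $J$ is a bounded interval of positive
length. Let $\nu$ be the measure on $X \times \R$ for which $\nu (C) =
q^{-\ell} |J|$. Under the normalised restriction of $\nu$ to $C$, the
digits $u_i$ with $i > \ell$ are independent and uniform on $D$.

For a point process $\eta$ on $X \times \R$, we denote by $\mu_k$ its
$k$th factorial moment measure. Thus $\mu_k (U)$ is the expected
number of ordered $k$-tuples of distinct points of $\eta$ that belong
to $U$, where multiple points are regarded as distinct. We do not
assume that $\mu_k$ is locally finite.

\begin{proposition} \label{pro:poisson}
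  Let $\eta$ be a point process on $X \times \R$ with the following
  properties.
  \begin{itemize}
  \item[a)] $\mu_1 = \nu$ and $\mu_2 \leq \nu^2$.
  \item[b)] For all $i$ and $j$, the law of $\eta$ is invariant under
    the map that interchanges the $i$th and the $j$th digit.
  \item[c)] Let $S = F \cup \{g\}$. If we restrict $\eta$ to $\{ u_1
    \in S - 1 \}$ and add $1$ to the first digit of every point, then
    the result has the same law as the restriction of $\eta$ to $\{
    u_1 \in S \}$.
  \end{itemize}
  Then $\eta$ is the Poisson process with intensity $\nu$.
\end{proposition}

A Poisson process is determined by its factorial moment measures, so
it is enough to prove that $\mu_k = \nu^k$ for all $k$. We do this by
induction.

\subsection{Notation for the induction}

From now until the end of Section~\ref{sec:lemmata}, we fix $k \geq 2$
and assume that
\begin{equation} \label{eq:induction}
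  \mu_j = \nu^j \qquad \text{for all } j < k.
\end{equation}

If $C$ is a box of level $\ell$, $i > \ell$ and $S \subset D^+$, then
$C^i [S]$ denotes the set obtained from the definition of $C$ by
replacing the condition $u_i \in D$ by $u_i \in S$. By a \emph{product
  box} we mean a set $\mathbf{C} = C_1 \times \cdots \times C_k$,
where the $C_r$ are boxes of the same level $\ell$. For $i > \ell$ we
associate to it the three sets
\begin{align*}
  T^i &= C_1^i [\{g-1\}] \times \prod_{r=2}^k C_r^i [F-1], \\
  P^i &= C_1^i [\{g\}] \times \prod_{r=2}^k C_r^i [F], \\
  R^i &= C_1^i [\{g\}] \times C_2 \times C_3 \times \prod_{r=4}^k
  C_r^i [F].
\end{align*}
If $k = 2$, the factor $C_3$ is omitted. We have $T^i \subset
\mathbf{C}$ and $P^i \subset R^i$, and
\begin{equation} \label{eq:volumes}
  \nu^k (T^i) = \nu^k (P^i) = \frac{\rho^{k-1}}{q} \nu^k (\mathbf{C}),
  \qquad \nu^k (R^i) \leq \rho^{-2} \nu^k (P^i).
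\end{equation}
Because of b), property c) holds for the $i$th digit as well as for
the first. Therefore
\begin{equation} \label{eq:shift}
  \mu_k (T^i) = \mu_k (P^i).
\end{equation}

\subsection{Three lemmata} \label{sec:lemmata}

The first lemma computes $\mu_k (R^i)$. It is important that at most
two factors of $R^i$ have an unrestricted $i$th digit, however large
$k$ is.

\begin{lemma} \label{lem:extra}
  For every product box of level $\ell$ and every $i > \ell$, we have
  $\mu_k (R^i) = \nu^k (R^i)$.
\end{lemma}

\begin{proof}
  Define a measure $Q$ by
  \[
  \int \Phi \dd Q = \E \sum \Phi (\eta, z_4, \ldots, z_k),
  \]
  where the sum is over all tuples of distinct points of $\eta$ with
  $z_r \in C_r$. If $k \leq 3$, then $Q$ is just the law of $\eta$. By
  \eqref{eq:induction}, $Q$ is finite.

  For $i > \ell$, let $I_i$ be the indicator of the event that all of
  $z_4, \ldots, z_k$ have their $i$th digit in $F$, and put
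  \[
  Z_i = \eta (C_1^i [\{g\}]), \qquad a = \nu (C_1)/q, \qquad
  \zeta_i = I_i (Z_i - a).
  \]
  The sets $C_1^i [\{g\}]$, $i > \ell$, have $\nu$-measure $a$. They are
  disjoint from each other and from all the $C_r$. Hence, for $i \neq
  j$,
  \begin{gather*}
    \int I_i Z_i \dd Q = a \int I_i \dd Q, \qquad
    \int I_i I_j Z_i \dd Q = a \int I_i I_j \dd Q, \\
    \int I_i Z_i (Z_i - 1) \dd Q \leq a^2 \int I_i \dd Q, \qquad
    \int I_i I_j Z_i Z_j \dd Q \leq a^2 \int I_i I_j \dd Q.
  \end{gather*}
  Indeed, if $k \geq 3$, every integral here counts tuples of at most
  $k-1$ distinct points, and \eqref{eq:induction} gives equality
  throughout. If $k = 2$, we use a). It follows that $\int \zeta_i^2
  \dd Q \leq a \int 1 \dd Q$ and $\int \zeta_i \zeta_j \dd Q \leq 0$,
  so
  \begin{equation} \label{eq:lln}
    \frac{1}{L} \sum_{i = \ell+1}^{\ell+L} \zeta_i \to 0 \quad
    \text{in } L^2 (Q), \text{ as } L \to \infty.
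  \end{equation}

  Let $W$ be the number of pairs $(z_2, z_3) \in C_2 \times C_3$ of
  points of $\eta$ such that $z_2, \ldots, z_k$ are distinct. If $k =
  2$, let $W = \eta (C_2)$. Interchanging two digits with indices $i,j
  > \ell$ maps each $C_r$ to itself. By b) it preserves $Q$, and it
  leaves $W$ unchanged and interchanges $\zeta_i$ and $\zeta_j$. Thus,
  for each $K > 0$, the integral $\int \min \{W,K\} \zeta_i \dd Q$
  does not depend on $i > \ell$. By \eqref{eq:lln} it is zero, that is,
  \[
  \int \min \{W,K\} I_i Z_i \dd Q = a \int \min \{W,K\} I_i \dd Q.
  \]
  Let $K \to \infty$ and use monotone convergence. The left-hand side
  tends to $\mu_k (R^i)$. The right-hand side tends to $a$ times the
  $\mu_{k-1}$-measure of the product of the last $k-1$ factors of
  $R^i$, and this is $\nu^k (R^i)$ by \eqref{eq:induction}.
\end{proof}

\begin{lemma} \label{lem:bounded}
  We have $\mu_k \leq (2 \rho - 1)^{-1} \nu^k$.
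\end{lemma}

\begin{proof}
  For $k = 2$ this follows from a), so let $k \geq 3$. It is enough to
  prove the inequality on a product box $\mathbf{C}$, of level $\ell$
  say.

  For $(z_1, \ldots, z_k) \in \mathbf{C}$ and $i > \ell$, let $U_i$ be
  the indicator of the event that the $i$th digit of $z_1$ is $g-1$
  and the $i$th digits of $z_4, \ldots, z_k$ are in $F-1$. Let $V_i$
  and $V_i'$ be the indicators of the events that the $i$th digit of
  $z_2$, respectively $z_3$, is in $F-1$. Then
  \[
  \chi_{T^i} = U_i V_i V_i' \geq U_i V_i + U_i V_i' - U_i.
  \]
  Each term on the right depends on at most $k-1$ of the points.

  If a set of $(k-1)$-tuples is null for $\mu_{k-1} = \nu^{k-1}$, then
  almost surely it contains no tuple of distinct points of $\eta$. So
  the $k$-tuples that have a subtuple in this set form a $\mu_k$-null
  set. We may therefore apply the strong law of large numbers to each
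  of the three terms, and get
  \[
  \liminf_{L \to \infty} \frac{1}{L} \sum_{i=\ell+1}^{\ell+L}
  \chi_{T^i} \geq \frac{\rho^{k-3}}{q} (2 \rho - 1)
  \]
  $\mu_k$-almost everywhere on $\mathbf{C}$. On the other hand,
  \eqref{eq:shift}, Lemma~\ref{lem:extra} and \eqref{eq:volumes} give
  \[
  \mu_k (T^i) = \mu_k (P^i) \leq \mu_k (R^i) \leq \frac{\rho^{k-3}}{q}
  \nu^k (\mathbf{C})
  \]
  for all $i > \ell$. By Fatou's lemma, $(2\rho - 1) \mu_k
  (\mathbf{C}) \leq \nu^k (\mathbf{C})$.
\end{proof}

\begin{lemma} \label{lem:equal}
  We have $\mu_k = \nu^k$.
\end{lemma}

\begin{proof}
  Write $\Delta = \mu_k - \nu^k$, and let $\kappa$ be the supremum of
  $|\Delta (\mathbf{C})| / \nu^k (\mathbf{C})$ over all product boxes
  of all levels. By Lemma~\ref{lem:bounded}, $\kappa$ is finite.

  Fix a product box $\mathbf{C}$ of level $\ell$. The averages $L^{-1}
  \sum_{i=\ell+1}^{\ell+L} \chi_{T^i}$ converge to $\rho^{k-1}/q$ at
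  $\nu^k$-almost every point of $\mathbf{C}$, and hence, by
  Lemma~\ref{lem:bounded}, at $\mu_k$-almost every point. By b), $\mu_k
  (T^i)$ does not depend on $i > \ell$. Dominated convergence now shows
  that
  \[
  \mu_k (T^i) = \frac{\rho^{k-1}}{q} \mu_k (\mathbf{C}).
  \]
  Take $i = \ell + 1$. Using \eqref{eq:volumes} and \eqref{eq:shift},
  and then $\Delta (R^i) = 0$, we obtain
  \[
  \frac{\Delta (\mathbf{C})}{\nu^k (\mathbf{C})} =
  \frac{\Delta (P^i)}{\nu^k (P^i)} =
  - \frac{\Delta (R^i \setminus P^i)}{\nu^k (P^i)}.
  \]
  The set $R^i \setminus P^i$ is a finite disjoint union of product
  boxes of level $\ell + 1$. Hence
  \[
  |\Delta (R^i \setminus P^i)| \leq \kappa \, \nu^k (R^i \setminus P^i)
  \leq \kappa (\rho^{-2} - 1) \nu^k (P^i).
  \]
  Taking the supremum over $\mathbf{C}$, we find that $\kappa \leq
  (\rho^{-2} - 1) \kappa$. By \eqref{eq:overlap} we have $\rho^{-2} -
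  1 < 1$, and so $\kappa = 0$.
\end{proof}

This completes the induction, and Proposition~\ref{pro:poisson} is
proved.

\subsection{Passing to the limit}

We now prove Theorem~\ref{the:criterion}. The processes $\xi_{A_N}$
have intensity one, so their laws are tight. Suppose that they
converge in distribution to $\xi$ along some subsequence, to which we
restrict $N$ from now on. We must show that $\xi$ is a Poisson process
of intensity one.

Fix $m$, take $y_p$ and $\gamma$ as in the theorem, and put $N' = q^m
M$. By i) we have $N'/N \to 1$. We regard $u \in (D^+)^m$ as an element
of $X$ by appending infinitely many copies of a fixed element of
$D$. Let $x \in \T$ be uniformly random, and let $\gamma^*$ be
obtained from $\gamma$ by an independent, uniformly random permutation
of its $m$ coordinates. Let $\eta_{m,N}$ be the point process on $X
\times \R$ with the points
\[
\bigl( u,\ N' (y_p + u \cdot \gamma^* - x + l) \bigr), \qquad 1 \leq p
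\leq M,\ u \in (D^+)^m,\ l \in \Z.
\]

By construction, $\eta_{m,N}$ satisfies b) for $i,j \leq m$. It
satisfies c), since $x - \gamma_1^*$ is also uniform and independent of
the permutation. If $C$ is a box of level at most $m$, then $\E\,
\eta_{m,N} (C) = \nu (C)$.

Let $C$ and $C'$ be boxes of level at most $m$, with intervals $J$ and
$J'$, and put $\psi (t) = |J \cap (J' + q^m t)|$. Condition on the
permutation, and fix $u, u' \in (D^+)^m$. For large $N$, the expected
number of ordered pairs of distinct points of $\eta_{m,N}$ in $(\{u\}
\times J) \times (\{u'\} \times J')$ equals
\[
\frac{1}{N'} \sum_{\substack{p,p' \\ (p,u) \neq (p',u')}} \sum_{l \in
  \Z} \psi \bigl( M (y_p - y_{p'} + (u - u') \cdot \gamma^* + l)
\bigr).
\]
The function $\psi$ is continuous and has compact support. Majorising
it by step functions and using ii), we see that the upper limit of
this expression, as $N \to \infty$, is at most $q^{-m} \int \psi =
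q^{-2m} |J| |J'|$. We sum over $u$ and $u'$. If $\mu_2^{m,N}$ denotes
the second factorial moment measure of $\eta_{m,N}$, the result is
\begin{equation} \label{eq:second}
  \limsup_{N \to \infty} \mu_2^{m,N} (C \times C') \leq \nu (C) \nu (C').
\end{equation}

For a point measure $\eta$ on $X \times \R$, let $\pi (\eta)$ be the
projection to $\R$ of its restriction to $D^\N \times \R$. The map
$\pi$ is continuous in the vague topology, because $D^\N$ is compact
and open in $X$. Moreover $\pi (\eta_{m,N}) = \xi_{A'}$, where $A'$ is
the list in i). The expected number of added or deleted points in a
bounded window is $o(1)$, and $N'/N \to 1$. So for each fixed $m$, the
process $\pi (\eta_{m,N})$ converges in distribution to $\xi$.

We can now choose $N_m$ growing so quickly that the processes $\eta_m
= \eta_{m,N_m}$ have two further properties. First, $\pi (\eta_m)$
converges in distribution to $\xi$. Second, \eqref{eq:second} holds
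along the sequence $(m,N_m)$, for every pair of boxes whose intervals
are open with rational endpoints. The intensities of the $\eta_m$ are
bounded on compact sets, so a subsequence converges in distribution to
a point process $\eta$.

Properties b) and c) pass to $\eta$, since they are expressed by
homeomorphisms between sets that are both open and closed. The number
of pairs of distinct points in an open set is lower semicontinuous in
the vague topology, and so $\mu_2 \leq \nu^2$ by Fatou's lemma. The
bound on the second moments makes the variables $\eta_m (C)$ uniformly
integrable, which gives $\mu_1 = \nu$. Thus
Proposition~\ref{pro:poisson} applies, and $\eta$ is the Poisson
process with intensity $\nu$. Consequently $\xi$, which has the law of
$\pi (\eta)$, is a Poisson process of intensity one. \qed

\section{Proofs of Theorems~\ref{the:digits} and
  \ref{the:palindromes}} \label{sec:applications}

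The main task is to verify assumption ii) of
Theorem~\ref{the:criterion}. In Section~\ref{sec:energy} we bound the
additive energy of the integers with missing digits, and in
Section~\ref{sec:fourier} we show that such a bound controls the pair
correlation. The two theorems then follow in
Sections~\ref{sec:missing} and \ref{sec:palindromes}.

\subsection{An estimate on additive energy} \label{sec:energy}

For a finite set $B \subset \Z$, let $\mathcal{E} (B)$ be the number
of solutions of $s_1 + s_2 = s_3 + s_4$ in $B$. With $e(t) = e^{2 \pi
  i t}$, it is the fourth power of the $L^4$ norm on $\T$ of the
function $\sum_{s \in B} e(st)$.

\begin{lemma} \label{lem:energy}
  Let $(a_n)$ be as in Theorem~\ref{the:digits}, let $q = \# D$, and
  define $\delta > 0$ by $q^{3-\delta} = q^3 - 1$. Then $\mathcal{E}
  (\{ a_1, \ldots, a_M \}) = O(M^{3-\delta})$.
\end{lemma}

\begin{proof}
  Let $S_j = \{\, \sum_{0 \leq i < j} d_i b^i : d_i \in D \,\}$. We
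  count the triples $s_1, s_2, s_3 \in S_j$ with $s_1 + s_2 - s_3 \in
  S_j$ by choosing their digits from right to left. When the digits at
  the lower positions have been chosen, the next digit of $s_1 + s_2 -
  s_3$ is $d + d' - d'' + c$ modulo $b$. Here $d, d', d''$ are the next
  digits of $s_1, s_2, s_3$, and the carry $c$ is already determined.

  Suppose that all $q^3$ choices give a digit in $D$. By
  \eqref{eq:overlap}, the difference $d' - d''$ can be both $0$ and
  $1$, so $D + c$ and $D + c + 1$ both coincide with $D$ modulo
  $b$. Then $D + 1$ coincides with $D$ modulo $b$, which is impossible
  for a non-empty proper set of residues. Hence at most $q^3 - 1$
  choices are allowed at each position, and $\mathcal{E} (S_j) \leq
  q^{(3-\delta) j}$.

  The numbers $a_1, \ldots, a_M$ lie in $S_1 \cup \cdots \cup S_n$ for
  some $n$ with $q^n = O(M)$. The lemma follows from the triangle
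  inequality in $L^4$.
\end{proof}

\subsection{A pair correlation estimate using Fourier analysis}
\label{sec:fourier}

Apart from the presence of the shifts $t_j$, the next proposition is
essentially contained in \cite{ALL}, and the variance estimate follows
the method of \cite{RS}. We include the short proof.

\begin{proposition} \label{pro:pairs}
  Let $K > 0$ and $0 < \delta \leq 1$. For $j \geq 1$, let $B_j$ be a
  set of $M_j$ integers and let $t_j$ be an integer. Assume that $t_j$
  and the elements of $B_j$ are $O(M_j^K)$, that $\mathcal{E} (B_j) =
  O(M_j^{3-\delta})$, and that $\sum_j M_j^{-c} < \infty$ for every $c
  > 0$. Then, for all $\alpha$ outside a set of Hausdorff dimension at
  most $1 - \delta/(2K+6)$, the following holds. For every bounded
  interval $J$, the number of $(a,a') \in B_j^2$ with
  \[
  a - a' + t_j \neq 0 \quad \text{and} \quad \alpha (a - a' + t_j) \in
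  J/M_j + \Z
  \]
  is at most $(|J| + o(1)) M_j$ as $j \to \infty$.
\end{proposition}

\begin{proof}
  We may restrict to $\alpha \in [0,1]$. Fix an interval $J$ with
  rational endpoints and a rational $\varepsilon > 0$. Implied
  constants may depend on these. We take $j$ large and drop it from the
  notation.

  Let $H = \lceil M/\varepsilon \rceil$. Selberg's construction
  \cite[Chapter~1]{Montgomery} gives a trigonometric polynomial $\phi$
  of degree at most $H$, which majorises the indicator function of the
  arc $J/M$ and has integral $|J|/M + 1/(H+1)$. As $\phi \geq 0$, all
  its Fourier coefficients satisfy $|\hat{\phi} (h)| \leq \hat{\phi}
  (0) \leq (|J| + \varepsilon)/M$.

  For $v \neq 0$, let $r(v)$ be the number of $(a,a') \in B^2$ with $a
  - a' + t = v$. Then $\sum r(v) \leq M^2$ and $\sum r(v)^2 \leq
  \mathcal{E} (B)$. The number of pairs in the proposition is at most
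  $(|J| + \varepsilon + f(\alpha)) M$, where
  \[
  f (\alpha) = \frac{1}{M} \sum_{v \neq 0} \sum_{0 < |h| \leq H} r(v)
  \hat{\phi} (h) e (h v \alpha).
  \]
  The frequencies $hv$ that occur are non-zero and $O(M^{K+1})$, so
  each of them has $O(M^{\delta/2})$ divisors. By Parseval's formula
  and the Cauchy--Schwarz inequality,
  \[
  \int_0^1 |f|^2 \dd \alpha = O \Bigl( M^{-4 + \delta/2} H \sum_{v \neq
    0} r(v)^2 \Bigr) = O (M^{-\delta/2}).
  \]

  We also have $|f'| = O(M^{K+2})$. Divide $[0,1]$ into $\lceil
  M^{K+3} \rceil$ intervals of equal length. If one of them contains a
  point where $f > 2\varepsilon$, then $f > \varepsilon$ on all of
  it. So there are $O(M^{K+3-\delta/2})$ such intervals. If $s > 1 -
  \delta/(2K+6)$, then the sum of the $s$th powers of their lengths is
  bounded by a negative power of $M_j$, and is summable in $j$. Hence
  the $\alpha$ for which $f(\alpha) > 2\varepsilon$ for infinitely
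  many $j$ form a set of dimension at most $1 - \delta/(2K+6)$. Taking
  the union over the countably many $J$ and $\varepsilon$ finishes the
  proof.
\end{proof}

\subsection{Missing digits} \label{sec:missing}

We prove Theorem~\ref{the:digits}. Since $D$ is a proper subset of
$\{0, \ldots, b-1\}$, we can choose $g \in \{0, \ldots, b-1\}
\setminus D$ at distance one from $D$. Given $m$ and $N$, put
\[
M = \lfloor N/q^m \rfloor, \qquad y_p = \alpha b^m a_p, \qquad
\gamma_i = \alpha b^{i-1}.
\]
The terms of $(a_n)$ that are at least $b^m$ are exactly the integers
\begin{equation} \label{eq:integers}
  b^m a_p + \sum_{i=1}^m u_i b^{i-1}
\end{equation}
with $p \geq 1$ and $u \in D^m$, and those with a smaller $p$ come
first. Hence i) holds, and the number of added and deleted points is
even bounded for each $m$.

Since $D^+ \subset \{0, \ldots, b-1\}$, the integers
\eqref{eq:integers} remain distinct when $u$ ranges over
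$(D^+)^m$. Given $u, u' \in (D^+)^m$, we apply
Proposition~\ref{pro:pairs} with
\[
M_j = \lceil e^{\sqrt{j}} \rceil, \qquad B_j = \{ b^m a_1, \ldots, b^m
a_{M_j} \}, \qquad t_j = \sum_{i=1}^m (u_i - u_i') b^{i-1}.
\]
We can take $K = \theta$, and $\delta$ as in Lemma~\ref{lem:energy}.
These two numbers do not depend on $m$, $u$ or $u'$. So there is a
single set of dimension at most $1 - \delta/(2\theta + 6)$, outside of
which ii) holds for all $m$, $u$, $u'$ and $J$, as long as $M$ runs
through the numbers $M_j$.

For a general $M$, choose $j$ with $M_{j-1} < M \leq M_j$. Then $M_j/M
\to 1$. If $J'$ is a bounded open interval containing the closure of
$J$, then $J/M \subset J'/M_j$ for large $M$. The count in ii) for $M$
and $J$ is then at most the count for $M_j$ and $J'$, which is at most
$(|J'| + o(1)) M$. As $|J'|$ can be taken arbitrarily close to $|J|$,
assumption ii) holds in full. Theorem~\ref{the:criterion} now gives
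Theorem~\ref{the:digits}. \qed

\subsection{Palindromes} \label{sec:palindromes}

For Theorem~\ref{the:palindromes} we need to know that carries cannot
produce relations between palindromes.

\begin{lemma} \label{lem:carry}
  Let $e_0, \ldots, e_{n-1}$ be integers with $e_i = e_{n-1-i}$ and
  $|e_i| \leq 2b - 2$. If $\sum e_i b^i = 0$, then all $e_i$ are zero.
\end{lemma}

\begin{proof}
  Suppose not, and let $i$ be the least index with $e_i \neq 0$. Then
  $b$ divides $e_i$. The highest non-zero term is $e_i b^{n-1-i}$, and
  it has modulus at least $b^{n-i}$. The sum of the other terms has
  modulus less than $2 b^{n-1-i}$, a contradiction.
\end{proof}

Take $D = \{0, \ldots, b-1\}$ and $g = b$. Then $\rho = (b-1)/b \geq
3/4$. Fix $m$, let $n > 2m+2$, and put $c_i = b^i + b^{n-1-i}$ for $1
\leq i \leq m$. Let $B_n$ consist of the elements of $\mathcal{P}_n$
in which the coefficients of $b, b^2, \ldots, b^m$ are zero. Its
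cardinality $M$ is comparable to $b^{n/2}$, and $\mathcal{P}_n$ is the
set of the numbers
\[
a + \sum_{i=1}^m u_i c_i, \qquad a \in B_n,\ u \in D^m.
\]
So i) holds with $\gamma_i = \alpha c_i$, and with $y_p$ running
through the points $\alpha a$, $a \in B_n$.

By Lemma~\ref{lem:carry}, the numbers $a + \sum u_i c_i$ remain
distinct when $u$ ranges over $(D^+)^m$. The lemma also shows that a
relation $s_1 + s_2 = s_3 + s_4$ in $\mathcal{P}_n$ holds digit by
digit. At each position, at least one of the $b^3$ triples of digits
of $s_1, s_2, s_3$ is therefore impossible. Thus
\[
\mathcal{E} (B_n) \leq (b^3 - 1)^{\lceil n/2 \rceil} = O(M^{3-\delta}),
\qquad \text{where } b^{3-\delta} = b^3 - 1.
\]
Proposition~\ref{pro:pairs}, with $K = 2$ and $t_n = \sum (u_i - u_i')
c_i$, gives ii) for all $\alpha$ outside a set of dimension at most $1
- \delta/10$. Hence Theorem~\ref{the:palindromes} follows from
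Theorem~\ref{the:criterion}. \qed

\end{document}
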